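\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Closed Geodesics on Contact Sub-Riemannian Three-Manifolds]{On the Existence of Infinitely Many Closed Geodesics on Contact Sub-Riemannian Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

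\begin{document}

\begin{abstract}
We prove that every sub-Riemannian metric on a closed contact three-manifold has infinitely many simple closed geodesics. Their number grows at least quadratically with the length, and the number of all closed geodesics grows faster than quadratically. No genericity is assumed, and the same holds for sub-Finsler metrics, reversible or not. The geodesics bifurcate from closed orbits of a Reeb flow, which appears as the slow drift near the symplectic minimum of the geodesic Hamiltonian. Degenerate Reeb orbits need not survive perturbations, so the proof requires a second result: every Reeb flow on a closed three-manifold has a homologically essential set of closed orbits, even when its closed orbits are not isolated.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Whether a closed manifold must carry infinitely many closed geodesics is one of the basic questions of global variational calculus. For Riemannian surfaces the answer is positive, the last case being due to Bangert and Franks \cite{Ban,Fra}, and a recent preprint gives a positive answer for Riemannian spheres and three-manifolds \cite{OAI}. For Finsler metrics it is negative, by Katok's examples \cite{Zil}. Much less is known in sub-Riemannian geometry, apart from explicit examples such as \cite{KV}. Lerario and Mondino \cite{LM} proved that every closed contact sub-Riemannian manifold has one closed geodesic, and proposed extending the multiplicity theory to this setting. In dimension three, Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT21} conjectured that closed geodesics accumulate on every \emph{non-degenerate} closed orbit of the canonical Reeb flow. Colin de Verdi\`ere \cite{CdV} proved this, and so obtained infinitely many closed geodesics for generic metrics. Here we settle the three-dimensional contact case for \emph{all} metrics. Our approach is the one by which Benedetti, Bimmermann and Sanjay \cite{BBS} study Zoll flows near a symplectic minimum.

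\subsection{The Sub-Finsler Setting}
Let $(M,\xi)$ be a closed connected contact three-manifold. A \emph{sub-Finsler metric} is a positively one-homogeneous function $F\colon\xi\to[0,\infty)$ such that, away from the zero section, $F^2$ is smooth with positive-definite fiberwise Hessian. It is \emph{sub-Riemannian} if $F^2$ is fiberwise quadratic. Let $F^*$ be the dual norm on $\xi^*$, and set
\[
H\colon T^*M\to[0,\infty),\qquad H(q,p):=\tfrac12F^*(p|_{\xi_q})^2,\qquad \Sigma:=H^{-1}(\tfrac12).
\]
The \emph{geodesics} are the projections to $M$ of the Hamiltonian orbits in $\Sigma$. In the sub-Riemannian case they are exactly the unit-speed curves tangent to $\xi$ that locally minimize length \cite{Mon}. If $\lambda$ is the restriction of the Liouville form to $\Sigma$, the orbits are tangent to $\ker d\lambda$, and length is the integral of $\lambda$.

\begin{definition}
We denote by $\cG(\ell)\in\mathbb N\cup\{0,\infty\}$ the number of distinct images of closed geodesics of length at most $\ell$. We denote by $\cG_{\rm s}(\ell)$ the corresponding number for \emph{simple}, that is embedded, closed geodesics.
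\end{definition}

Suppose that $\xi=\ker\alpha$ is coorientable, as is always true on a double cover. Multiplying $\alpha$ by a positive function $f$ divides the $d\alpha$-area of
\begin{equation}\label{e:area}
\{u\in\xi_q\ |\ F^*(\iota_ud\alpha|_{\xi_q})\leq1\}
\end{equation}
by $f(q)$. The \emph{canonical contact form} is the one, unique up to sign, for which this area is $1$ at every point. Let $R$ be its Reeb vector field, and let $\pi\colon Y\to M$ be the circle bundle $\{F^*=1\}\subset\xi^*$. We extend each $p\in Y$ to a covector by $p(R)=0$. The map $(p,\rho)\mapsto p+\rho\alpha$ identifies $Y\times\R$ with $\Sigma$, and
\begin{equation}\label{e:lambda}
\lambda=\rho\,\alpha+\vartheta,\qquad \vartheta_p:=p\circ d\pi .
\end{equation}
We will work in the region where $\e:=1/\rho$ is small and positive. Rescaling covectors by $\e$ turns this into the study of the energy $\tfrac12\e^2$ near the set $\{\rho\alpha\ |\ \rho>0\}$. This set is a symplectic submanifold on which $H$ is minimal, and it is Morse--Bott in the sub-Riemannian case.

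\subsection{A Crucial Example: Heisenberg Helices}\label{ex:heis}
On $\R^2\times\R/T\Z$ take $\alpha=dz+\frac\pi2(x\,dy-y\,dx)$ and $F^2=dx^2+dy^2$. This form is canonical, and its Reeb orbits have period $T$. A clockwise circle of radius $\e/\pi$ in the plane lifts to a geodesic which rises by $\e^2$ at each turn. The geodesic closes after $k$ turns and $j$ circuits of the Reeb orbit if $k\e^2=jT$, and its length is then $2\sqrt{jkT}$. The geodesics that we find in general are helices of this kind, with $j$ fixed and $k$ large.

\subsection{The Main Theorem in the Sub-Finsler Setting}

\begin{bigthm}\label{thmA}
Every sub-Finsler metric on a closed contact three-manifold satisfies
\[
\liminf_{\ell\to\infty}\frac{\cG_{\rm s}(\ell)}{\ell^2}>0,\qquad\qquad \lim_{\ell\to\infty}\frac{\cG(\ell)}{\ell^2}=\infty .
\]
In particular, every closed contact sub-Riemannian three-manifold has infinitely many geometrically distinct simple closed geodesics.
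\end{bigthm}

Thus Katok's examples have no counterpart on contact three-manifolds. The proof has three steps.\medskip

\textit{Step 1.} We bring $\lambda$ into a normal form in which, up to an error of infinite order in $\e$, the motion is a fast rotation of the fibers of $Y$ together with a drift close to the Reeb flow. This is the analogue of \cite[Sections 7 and 8]{BBS}. For sub-Riemannian metrics, related normal forms are due to Melrose \cite{Mel} and to Colin de Verdi\`ere--Hillairet--Tr\'elat \cite{CHT18,CHT21}.

\textit{Step 2.} We choose $\e$ so that the fast rotation closes up, as in the Birkhoff--Lewis method \cite{BL} and in \cite{CdV}. This gives a finite-dimensional family of almost closed orbits. The differential of their action pairs non-degenerately with their failure to close, although different directions carry different powers of $\e$. This idea comes from the version of Bottkol's argument \cite{Bot} in \cite[Section 4]{BBS}.

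\textit{Step 3.} We find critical points of the action and count the resulting geodesics. For this we need closed Reeb orbits that persist for topological reasons. Our second theorem supplies them.

\subsection{The Reeb Setting}
Let $\alpha$ now be any contact form on $M$, with kernel $\xi$, Reeb vector field $R$ and Reeb flow $\phi^t$. If $q$ lies on a closed orbit, we write $T(q)$ for the minimal period and $L_q:=d_q\phi^{T(q)}|_{\xi_q}$. The orbit is \emph{non-degenerate} if $1$ is not an eigenvalue of $L_q$. Since $\det L_q=1$, a degenerate orbit satisfies $(L_q-1)^2=0$. The form is \emph{Zoll} if all orbits are closed with the same minimal period.

If $B$ is a surface transverse to $R$, we identify $T_xB$ with $\xi_x$ by projecting along $R$. For a function $S$ on $B$ we define the vector field $X_S$ by $\iota_{X_S}d\alpha=dS$. We use a simple form of Conley's isolating blocks \cite{Con}.

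\begin{definition}
Let $S$ be a smooth function on a Riemannian surface $B$. A \emph{block} is a compact connected surface with corners $W\subset S^{-1}([a,b])$, for some $a<b$, whose boundary contains no critical point of $S$ and consists of
\[
\partial_-W:=W\cap S^{-1}(a),\qquad \partial_+W:=W\cap S^{-1}(b),
\]
and finitely many gradient arcs running from $\partial_-W$ to $\partial_+W$. Any of these parts may be empty. The block is \emph{essential} if $H_*(W,\partial_-W;\mathbb Q)\neq0$.
\end{definition}

\begin{definition}\label{d:family}
An \emph{essential family} is a non-empty compact union $K$ of degenerate closed orbits with the following properties.
\begin{enumerate}[(i)]
\item The function $T$ is continuous on $K$, and $\xi|_K$ is trivial.
\item There are a surface $B$ transverse to $R$, meeting each orbit in $K$ exactly once, and a smooth function $S$ on $B$ with compact critical set $K_0:=K\cap B$. In local coordinates around any $x_0\in K_0$, the return map $P$ of $B$ satisfies
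\begin{equation}\label{e:generates}
P(x)-x=\big(\tfrac12(1+L_{x_0})+o(1)\big)X_S(x)\qquad\text{as }x\to x_0 .
\end{equation}
\item For some Riemannian metric on $B$, every neighborhood of $K_0$ contains an essential block of $S$.
\end{enumerate}
\end{definition}

\subsection{A Crucial Example: A Removable Orbit}
Near $\{0\}\times\R/\Z\subset\R^2\times\R/\Z$, consider $\alpha=(1+x^2+y^3+\delta y)\,dz+\frac12(x\,dy-y\,dx)$. For $\delta=0$ the core circle is a closed orbit. For small $\delta>0$ the coordinate $x$ is strictly monotone along the flow, and no closed orbit remains. Hence the mere existence of a closed Reeb orbit, proved by Taubes \cite{Tau}, is not enough for a perturbation argument.

\subsection{The Main Theorem in the Reeb Setting}

\begin{bigthm}\label{thmB}
Every contact form on a closed connected three-manifold satisfies at least one of the following conditions:
\begin{enumerate}[(a)]
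\item it has a non-degenerate closed orbit;
\item it is Zoll;
\item it has an essential family.
\end{enumerate}
\end{bigthm}

Suppose that (a) and (b) fail. For a suitable $C$, the orbits of period at most $C$ then form a set $K$ satisfying (i) and (ii). We prove (iii) by contradiction in two steps.\medskip

\textit{Step 1.} If there are no essential blocks, the critical points of $S$ can be removed. Since the critical values form a null set, the removal can be made $C^1$-small.

\textit{Step 2.} We turn this into a $C^1$-small change of $\alpha$ which destroys all orbits of period at most $C$. The spectral invariants of embedded contact homology forbid this.\medskip

The removal of an isolated fixed point of index zero of an area-preserving map was studied by Slaminka \cite{Sla}. Here the fixed set can be an arbitrary compact set, and iterates have to be controlled as well.

\begin{remark}
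We make no claim in higher dimensions. There the fast motion has several frequencies, and the arguments for Theorem \ref{thmB} are not available.
\end{remark}

\subsection{Plan of the Paper}
Sections \ref{s:nf}, \ref{s:action} and \ref{s:count} carry out the three steps which deduce Theorem \ref{thmA} from Theorem \ref{thmB}. The remaining sections prove Theorem \ref{thmB} and do not depend on them. Section \ref{s:prelim} constructs $K$, $B$ and $S$, and Sections \ref{s:crit} and \ref{s:orbits} contain the two removal steps.

\subsection{Notation}
All data are $C^\infty$, and $S^1=\R/\Z$. Pull-backs of forms by projections are not written. An object is $O(\e^\infty)$, or \emph{flat}, if it is smooth up to $\e=0$ and vanishes there to infinite order.

If $x_0$ is a fixed point of a smooth map $P$ and $L=d_{x_0}P$, then writing $P^j(x)-x$ as a telescoping sum gives
\begin{equation}\label{e:SS}
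P^j(x)-x=\big(1+L+\dots+L^{j-1}+o(1)\big)\big(P(x)-x\big)\qquad\text{as }x\to x_0 .
\end{equation}
This observation is due to Shub and Sullivan \cite{SS}.

\section{Theorem \ref{thmA}, Step 1: The Normal Form}\label{s:nf}
Until Section \ref{ss:end}, we assume that $\xi$ is coorientable and that $\alpha$ is the canonical contact form.

\subsection{Averaging to Infinite Order}
An auxiliary Euclidean structure on $\xi^*$ and radial projection make $Y$ a principal $S^1$-bundle. Let $\partial_\theta$ generate the action. For $p\in Y_q$, let $\bar p\in\xi_q^*$ be the mean of $p$ over the fiber, and define $u(p)\in\xi_q$ by
\[
\iota_{u(p)}d\alpha=-(p-\bar p).
\]
Then $u$ embeds $Y_q$ as the boundary of a translate of the negative of the set \eqref{e:area}. We choose the direction of the action so that
\begin{equation}\label{e:orient}
\tfrac12\int_{Y_q}d\alpha(u,\partial_\theta u)\,d\theta=-1 .
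\end{equation}
We regard $\lambda=\e^{-1}\alpha+\vartheta$ as a form on $Y\times(0,\infty)$.

\begin{theorem}\label{t:nf}
Let $\tau$ be a connection form on $Y$. There are an embedding $\Psi\colon Y\times[0,\e_0)\to Y\times[0,\infty)$ equal to the identity on $Y\times\{0\}$, a smooth function $f$, and a smooth family $\alpha_\e$ of contact forms on $M$ with $\alpha_0=\alpha$, such that
\begin{equation}\label{e:nf}
\Psi^*\lambda=\e^{-1}\alpha_\e+\e\tau+df+O(\e^\infty).
\end{equation}
The projection $\Pi\colon Y\times[0,\e_0)\to M$ of $\Psi$ satisfies $\partial_\e\Pi(\cdot,0)=u$.
\end{theorem}

\begin{proof}
We say that a one-form has \emph{order} $n$ if it equals $\e^n(a+b\,d\e/\e)$, where $a$ is a family of one-forms on $Y$ and $b$ is a function, both smooth up to $\e=0$. Smooth forms have order $0$, and forms of order $1$ are smooth. A vector field has order $n$ if it is $\e^n$ times a smooth field tangent to $Y\times\{0\}$. The Lie derivative along such a field raises the order of a form by $n$.

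Put $\Omega:=d(\e^{-1}\alpha)$. If $Z$ is the horizontal lift of $Z_\xi+z_1R+z_2\e\partial_\e$, with $Z_\xi\in\xi$, then
\[
\iota_Z\Omega=\e^{-1}\big(\iota_{Z_\xi}d\alpha-z_2\alpha+z_1\,d\e/\e\big).
\]
So every form of order $n$ which vanishes on $\partial_\theta$ is $\iota_Z\Omega$ for a unique horizontal $Z$ of order $n+1$.

Suppose that $\lambda_n=\e^{-1}\alpha+\sigma_n+\mu_n$, where $\sigma_n$ is smooth and $S^1$-invariant and $\mu_n$ has order $n$. We start with $\sigma_0=0$ and $\mu_0=\vartheta$. Let $\bar\mu_n$ be the average of $\mu_n$ under the action. Choose a smooth $g_n=O(\e^n)$ with $\partial_\theta g_n=(\mu_n-\bar\mu_n)(\partial_\theta)$, taking $g_0=0$. Define $Z_n$ by
\[
\iota_{Z_n}\Omega=-(\mu_n-\bar\mu_n-dg_n),
\]
and let $\psi_n$ be its time-one map. Note that $Z_0$ is the horizontal lift of $\e u$. The forms $\mathcal L_{Z_n}(\sigma_n+\mu_n)$ and $\mathcal L_{Z_n}^2(\e^{-1}\alpha)$ have order $n+1$. The formulas of Taylor and Cartan therefore give
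\[
\psi_n^*\lambda_n=\e^{-1}\alpha+(\sigma_n+\bar\mu_n)+\mu_{n+1}+d\big(g_n+\e^{-1}\alpha(Z_n)\big),
\]
with $\mu_{n+1}$ of order $n+1$. We put $\sigma_{n+1}:=\sigma_n+\bar\mu_n$ and drop the exact term to define $\lambda_{n+1}$.

The Taylor series at $\e=0$ of $\psi_0\circ\dots\circ\psi_n$, of $\sigma_n$, and of the accumulated primitives stabilize as $n\to\infty$. Borel's lemma yields $\Psi$, $f$ and a smooth invariant form $\sigma$ such that
\[
\Psi^*\lambda=\e^{-1}\alpha+\sigma+df+O(\e^\infty).
\]
In local coordinates, the projection of $\Psi$ to $M$ is $q+\e u+O(\e^2)$, and its last component is $\e+O(\e^3)$.

Up to a flat error, $I(q,\e):=\sigma(\partial_\theta)$ is the integral of $\lambda$ over $\Psi(Y_q\times\{\e\})$. By Stokes' theorem and \eqref{e:orient}, the term $\e^{-1}\alpha$ contributes $-\e+O(\e^2)$. The term $\vartheta$ contributes
\[
\e\int_{Y_q}(p-\bar p)(\partial_\theta u)\,d\theta+O(\e^2)=2\e+O(\e^2).
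\]
Thus $I=\e+O(\e^2)$, and we may take $I$ as the new coordinate $\e$. This preserves the shape of $\Psi^*\lambda$ and the derivative $\partial_\e\Pi(\cdot,0)$, and it achieves $\sigma(\partial_\theta)=\e$. Then $\sigma-\e\tau$ is the pull-back of a smooth form $a+b\,d\e$ on $M\times[0,\e_0)$. Subtracting the differential of $\int_0^\e b$ removes the $d\e$-component, and the rest is absorbed into $\e^{-1}\alpha_\e$.
\end{proof}

\subsection{The Flow near Closed Reeb Orbits}
Apply Theorem \ref{thmB} to $\alpha$, and fix one of the alternatives that holds. Let $K$ be a non-degenerate orbit in case (a), the whole of $M$ in case (b), and an essential family in case (c).

\begin{lemma}\label{l:tau}
There are a neighborhood $U$ of $K$, a connection form $\tau$ on $Y$ with $d\tau=0$ over $U$, and $\theta_0\in\R$ such that the following holds. If a loop in $Y|_U$ projects to a loop homotopic in $U$ to the $j$-fold cover of an orbit in $K$, then the integral of $\tau$ over it lies in $j\theta_0+\Z$.
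\end{lemma}

\begin{proof}
In cases (a) and (c), the bundle $Y$ is trivial near $K$. We take the product connection there, and $\theta_0=0$. In case (b), $M$ is a circle bundle over a surface, and $\xi$ is the pull-back of the tangent bundle of that surface. The second real cohomology of the surface is generated by a form whose pull-back is $d\alpha$. So the real Euler class of $Y$ vanishes, and $Y$ has a connection with $d\tau=0$. All Reeb orbits are freely homotopic, hence have the same holonomy.
\end{proof}

We apply Theorem \ref{t:nf} with this $\tau$, and from now on write $\lambda$ for $\Psi^*\lambda$. Over $U$ we have
\begin{equation}\label{e:dlambda}
d\lambda=\e^{-1}d\alpha_\e+d\e\wedge\big(\tau-\e^{-2}\hat\alpha_\e\big)+O(\e^\infty),\qquad \hat\alpha_\e:=\alpha_\e-\e\,\partial_\e\alpha_\e ,
\end{equation}
where $d\alpha_\e$ is the differential on $M$. Let $R_\e$ be the horizontal lift of the Reeb field of $\alpha_\e$. Without the error term, the kernel of \eqref{e:dlambda} is spanned by
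\[
X_0:=R_\e+\e^{-2}\nu\,\partial_\theta,\qquad \nu:=\hat\alpha_\e(R_\e)=1+O(\e).
\]
On the hyperplane $\ker\alpha_\e$ the form \eqref{e:dlambda} is non-degenerate, and every derivative of its inverse is bounded by a power of $\e^{-1}$. Hence the generator $X$ of $\ker d\lambda$ with $\alpha_\e(X)=1$ satisfies
\begin{equation}\label{e:X}
X=X_0+O(\e^\infty).
\end{equation}

Follow the orbit of $X$ from $(y,\e)$ for time $t$. Let $Q(t,y,\e)\in M$ be the projection of the endpoint, and let $\e+E(t,y,\e)$ be its last coordinate. Write the integral of $\tau$ along the arc as $\e^{-2}\Theta(t,y,\e)$.

\begin{lemma}\label{l:flow}
For $t$ in a bounded interval and $\pi(y)$ close enough to $K$, the maps $Q$, $E$, $\Theta$ extend smoothly to $\e=0$, and
\[
Q(t,y,0)=\phi^t(\pi(y)),\qquad\Theta(t,y,0)=t,\qquad E,\ \partial_\theta Q,\ \partial_\theta\Theta=O(\e^\infty).
\]
\end{lemma}

\begin{proof}
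We use variation of constants, as in \cite{CdV}. The flow $\Phi_0^t$ of $X_0$ is the flow of $R_\e$ followed by the rotation through $\e^{-2}\int_0^t\nu$. For this flow the statement is clear, with $E=\partial_\theta Q=\partial_\theta\Theta=0$. Every derivative of $\Phi_0^{\pm t}$ is bounded by a power of $\e^{-1}$, so the time-dependent field $(\Phi_0^t)^*(X-X_0)$ is flat. Its flow $\chi^t$ is therefore the identity up to a flat error, and the flow of $X$ is $\Phi_0^t\circ\chi^t$. It follows that $Q$, $E$, $\Theta$ differ by flat terms from the corresponding maps for $X_0$.
\end{proof}

\section{Theorem \ref{thmA}, Step 2: The Reduced Action}\label{s:action}

\subsection{Almost Closed Orbits}
Fix an integer $j\geq1$ and an auxiliary Riemannian metric on $M$, with exponential map $\exp$ and covariant derivative $\nabla$. Write $q=\pi(y)$. For a parameter $h\geq0$, consider the two equations
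\begin{equation}\label{e:closing}
\alpha_q\big(\exp_q^{-1}Q(t,y,\e)\big)=0,\qquad \e-h\sqrt{\Theta(t,y,\e)}=0
\end{equation}
in the unknowns $(t,\e)$. For $h=0$ and $q\in K$ they are solved by $(jT(q),0)$. There the Jacobian matrix is triangular with ones on the diagonal. Since $K$ is compact and $T$ is continuous on $K$, the implicit function theorem gives solutions $t_h(y)$, $\e_h(y)$. They are smooth in $(y,h)$ for $q$ in a neighborhood $U_j$ of $K$ and small $h\geq0$. We measure the failure to close by
\[
\Delta_h(y):=\exp_q^{-1}Q(t_h,y,\e_h)\in\xi_q,\qquad E_h(y):=E(t_h,y,\e_h).
\]
The quotient $\e_h/h$ is smooth and equals $\sqrt{t_0}$ at $h=0$. Lemma \ref{l:flow} and implicit differentiation give
\begin{equation}\label{e:flat}
E_h,\ \partial_\theta\e_h,\ \partial_\theta\Delta_h=O(h^\infty).
\end{equation}
Moreover, $t_0$ and $\Delta_0$ depend only on $q$, and $\phi^{t_0(q)}(q)=\exp_q\Delta_0(q)$. Differentiating this identity at $q\in K$, where $\Delta_0$ vanishes, gives
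\begin{equation}\label{e:dDelta}
\nabla_w\Delta_0=(L_q^j-1)w,\qquad w\in T_qM.
\end{equation}
On the right, and in \eqref{e:K0} below, $w$ stands for its projection to $\xi_q$ along $R$.

For $s\in[0,1]$ put $q_s:=\exp_q(s\Delta_h)$ and $e_s:=\e_h+sE_h$. Let $c_y(s):=(y_s,e_s)$, where $y_s$ is the horizontal lift of $q_s$ starting at $y$. For large integers $k$ we now set
\[
h=h_k:=(k+j\theta_0)^{-1/2}.
\]
Let $a_y$ be the orbit arc of $X$ which starts at $(y,\e_h)$ and has duration $t_h$. By \eqref{e:closing}, the integral of $\tau$ over $a_y$ is $h^{-2}=k+j\theta_0$, while its integral over $c_y$ is zero. The projections of the two paths to $M$ form a loop close to the $j$-fold cover of an orbit in $K$. By Lemma \ref{l:tau}, the paths $a_y$ and $c_y$ have the same endpoint. Given a constant $\kappa\geq0$, we define the \emph{reduced action}
\[
A_k\colon Y|_{U_j}\to\R,\qquad A_k(y):=h\Big(\int_{a_y}\lambda-\int_{c_y}\lambda\Big)+\frac\kappa2\,|\Delta_h(y)|^2 .
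\]

\subsection{Critical Points are Closed Orbits}
Let $w\in T_yY$, and let $\partial_w$ denote differentiation with respect to $y$ in the direction $w$. Since $a_y$ is tangent to $\ker d\lambda$, only $c_y$ contributes to the first variation of the integral of $\lambda$ over the loop:
\[
dA_k(w)=h\int_0^1d\lambda(\partial_sc_y,\partial_wc_y)\,ds+\kappa\langle\Delta_h,\nabla_w\Delta_h\rangle .
\]
For $v\in\xi_q$, let $v_s$ be the parallel transport of $v$ along $q_s$, lifted horizontally. Then $\partial_sc_y=(\Delta_h)_s+E_h\partial_\e$, so that
\begin{equation}\label{e:dA}
dA_k(w)=\cK_h(\Delta_h,w)+E_h\,\cM_h(w),
\end{equation}
where
\begin{align*}
\cK_h(v,w)&:=h\int_0^1d\lambda(v_s,\partial_wc_y)\,ds+\kappa\langle v,\nabla_w\Delta_h\rangle,\\
\cM_h(w)&:=h\int_0^1d\lambda(\partial_\e,\partial_wc_y)\,ds .
\end{align*}
These two expressions make sense for all small $h>0$. We identify tangent vectors of $M$ with their horizontal lifts.

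\begin{lemma}\label{l:pairing}
Uniformly over compact subsets of $U_j$, we have
\[
\cK_h(\cdot,\partial_\theta)=O(h^\infty),\qquad \cM_h(\partial_\theta)=h+O(h^\infty),\qquad \cM_h=O(h^{-1}).
\]
The pairing $\cK_h$ extends smoothly to $h=0$, and $\cK_0$ is $S^1$-invariant. For $q\in K$, $v\in\xi_q$ and $w\in T_qM$,
\begin{equation}\label{e:K0}
\cK_0(v,w)=\frac1{\sqrt{jT(q)}}\,d\alpha\big(v,\tfrac12(1+L_q^j)w\big)+\kappa\big\langle v,(L_q^j-1)w\big\rangle .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:flat}, we have $\partial_wc_y=\partial_\theta+O(h^\infty)$ for $w=\partial_\theta$. By \eqref{e:dlambda}, we have $\iota_{\partial_\theta}d\lambda=-d\e+O(\e^\infty)$ and $d\lambda=O(\e^{-2})$. This proves the three estimates. Next, \eqref{e:dlambda} gives
\[
h\,d\lambda(v_s,\partial_wc_y)=\frac h{e_s}\,d\alpha_{e_s}(v_s,\partial_wq_s)+\frac{h\,\partial_we_s}{e_s^2}\,\hat\alpha_{e_s}(v_s)+O(h^\infty).
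\]
As $e_s/h$ is smooth and positive, this extends smoothly to $h=0$, where it does not depend on the position of $y$ in its fiber. If $h=0$ and $q\in K$, then $e_s/h=\sqrt{jT(q)}$ and $v_s=v$, so the second term vanishes. Moreover, $\partial_wq_s=w+s\nabla_w\Delta_0$. Integrating in $s$ and using \eqref{e:dDelta} gives \eqref{e:K0}.
\end{proof}

\begin{lemma}\label{l:critical}
Let $W\subset U_j$ be a compact submanifold, possibly with corners, such that
\begin{equation}\label{e:nondeg}
\cK_0(v,\cdot)|_{T_qW}\neq0\qquad\text{for all }q\in W,\ v\in\xi_q\setminus\{0\}.
\end{equation}
If $k$ is large and $y$ is a critical point of the restriction of $A_k$ to $Y|_W$, then $a_y$ is a closed orbit of $X$.
\end{lemma}

\begin{proof}
Taking $w=\partial_\theta$ in \eqref{e:dA} gives $|E_h|\leq O(h^\infty)|\Delta_h|$. Taking $w\in T_qW$ and using \eqref{e:nondeg} gives $|\Delta_h|\leq O(h^{-1})|E_h|$. For small $h$, both $\Delta_h$ and $E_h$ must vanish. Hence $c_y$ is constant.
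\end{proof}

\section{Theorem \ref{thmA}, Step 3: Bifurcation and Counting}\label{s:count}

\subsection{The Bifurcation Theorem}
In case (a), we call $j$ \emph{admissible} if $L_q^j-1$ is invertible for $q\in K$. In cases (b) and (c), every $j\geq1$ is admissible. In all cases $j=1$ is admissible, and so are all primes with at most one exception.

\begin{theorem}\label{t:bif}
Let $j$ be admissible. For every large $k$ there is a closed orbit $\gamma_{j,k}$ of $X$, with period $T_k$ and initial point over $q_k\in M$, such that:
\begin{enumerate}
\item the integral of $\tau$ over $\gamma_{j,k}$ is $k+j\theta_0$, and $\e=(1+o(1))\sqrt{T_k/k}$ along $\gamma_{j,k}$;
\item the sequence $T_k$ is bounded, and every limit point of $(q_k,T_k)$ has the form $(q,jT(q))$ with $q\in K$;
\item the curve $\Pi\circ\gamma_{j,k}$ is a reparametrized closed geodesic of length $(2+o(1))\sqrt{kT_k}$.
\end{enumerate}
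\end{theorem}

\begin{proof}
In each case we choose $\kappa$ and $W$ so that \eqref{e:nondeg} holds, the zeros of $\Delta_0$ in $W$ lie in $K$, and $A_k$ has a critical point on $Y|_W$ for large $k$. Note that $dA_k$ converges uniformly over $W$ to $\cK_0(\Delta_0,\cdot)$, by \eqref{e:flat}, \eqref{e:dA} and Lemma \ref{l:pairing}.\medskip

\textit{Case (a).} Let $W$ be a small closed disc centered at $x_0\in K$ and tangent there to $\xi$. By \eqref{e:K0}, for large $\kappa$ the quadratic form $w\mapsto\cK_0\big((L^j_{x_0}-1)w,w\big)$ is positive-definite on $\xi_{x_0}$. If $W$ is small enough, then \eqref{e:nondeg} holds, and by \eqref{e:dDelta} the radial vector field $Z$ satisfies $\cK_0(\Delta_0,Z)>0$ on $W\setminus\{x_0\}$. For large $k$ we get $dA_k(Z)>0$ over $\partial W$. So the minimum of $A_k$ on $Y|_W$ is attained in the interior.\medskip

\textit{Case (b).} Take $\kappa=0$ and $W=M$. Since $L_q=1$, condition \eqref{e:nondeg} holds. The function $A_k$ has a minimum on the closed manifold $Y$.\medskip

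\textit{Case (c).} Take $\kappa=0$. Let $x_0\in K_0$ and $N:=L_{x_0}-1$, so that $N^2=0$. Then $\frac12(1+L_{x_0}^j)=1+\frac j2N$ has determinant one. In particular, \eqref{e:nondeg} holds on a neighborhood of $K_0$ in $B$.

For $x\in B$ near $x_0$, the point $P^j(x)$ is the local projection of $\exp_x\Delta_0(x)$ to $B$ along the Reeb flow. Together with \eqref{e:SS} and \eqref{e:generates}, this gives
\[
\Delta_0(x)=\Big(\big(j+\tfrac{j(j-1)}2N\big)\big(1+\tfrac12N\big)+o(1)\Big)X_S(x)=j\big(1+\tfrac j2N+o(1)\big)X_S(x)
\]
as $x\to x_0$. The map $1+\frac j2N$ preserves $d\alpha$, so \eqref{e:K0} yields
\[
\cK_0(\Delta_0(x),\cdot)|_{T_xB}=\sqrt{j/T(x_0)}\;d_xS+o(|d_xS|).
\]
Hence there is a neighborhood of $K_0$ in which $\cK_0(\Delta_0,\operatorname{grad}S)>0$ outside $K_0$. Choose an essential block $W$ in this neighborhood. We have $Y|_W=W\times S^1$, and for large $k$ we have $dA_k(\operatorname{grad}S)>0$ on $\partial W\times S^1$.

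Suppose that $A_k$ has no critical point on $W\times S^1$. A partition of unity gives a vector field $Z$ with $dA_k(Z)>0$ everywhere and $Z=\operatorname{grad}S$ near the boundary. Every orbit of $-Z$ leaves $W\times S^1$ in bounded time. It can do so only through $\partial_-W\times S^1$, where $Z$ is transverse. Thus $W\times S^1$ deformation retracts onto $\partial_-W\times S^1$. By the K\"unneth formula, $H_*(W,\partial_-W;\mathbb Q)=0$, a contradiction.\medskip

In all cases, Lemma \ref{l:critical} gives a closed orbit $\gamma_{j,k}$, and (1) holds by construction. Any limit point $q$ of $q_k$ is a zero of $\Delta_0$ in $W$. So $q\in K$ and $t_0(q)=jT(q)$, which proves (2). Finally, \eqref{e:nf} and \eqref{e:X} give $(\lambda-df)(X)=\e^{-1}(2+O(\e))$, and (3) follows by integration.
\end{proof}

By \eqref{e:X}, the projection of $\gamma_{j,k}$ to $M$ solves $\dot q=R+O(\e)$. Every subsequence of these projections therefore has a further subsequence converging in $C^1$ to the $j$-fold cover of an orbit in $K$.

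\subsection{Prime and Simple Geodesics}
A closed orbit is \emph{prime} if it is traversed only once.

\begin{lemma}\label{l:prime}
Let $\mathcal J$ be a finite set of admissible integers. The orbits $\gamma_{j,k}$ with $j\in\mathcal J$, $\gcd(j,k)=1$ and $k$ large enough are prime and pairwise distinct.
\end{lemma}

\begin{proof}
Suppose that, for some $j$ and infinitely many $k$ coprime to $j$, the orbit $\gamma_{j,k}$ is an $m$-fold cover with $m\geq2$. Since $R$ has no zeros, $m$ is bounded, and we may assume that it is constant. In the limit, some $q\in K$ has period $jT(q)/m$, so $m$ divides $j$. Lemma \ref{l:tau}, applied to the underlying loop, gives $(k+j\theta_0)/m\in(j/m)\theta_0+\Z$. So $m$ divides $k$, a contradiction.

Suppose next that two of these prime orbits, $\gamma_{j,k}$ and $\gamma_{j',k'}$, agree up to a time shift. Then $k+j\theta_0=k'+j'\theta_0$, so $j=j'$ implies $k=k'$. If this happened infinitely often for fixed $j\neq j'$, then in the limit the $j$-fold and the $j'$-fold covers of a Reeb orbit would have the same period. This is absurd.
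\end{proof}

\begin{lemma}\label{l:simple}
For large $k$, the closed geodesic $\Pi\circ\gamma_{1,k}$ is simple.
\end{lemma}

\begin{proof}
Suppose that, for infinitely many $k$, it takes the same value at times $t,t'$ which are distinct modulo the period. Along a subsequence the curves converge to a Reeb orbit traversed once, so we may assume that $t'-t\to0$.

In a local trivialization, write $\gamma_{1,k}(t)=(q,\theta,\e)$ and $\gamma_{1,k}(t')=(q',\theta',\e')$. By Theorem \ref{t:nf}, we have $\Pi(q,\theta,\e)=q+\e\,\tilde u(q,\theta,\e)$, where $\tilde u$ is smooth and equals $u$ at $\e=0$. Since $\dot q=R+O(\e)$ and $\dot\e=O(\e^\infty)$, subtracting the two values of $\Pi$ gives
\[
0=(t'-t)\big(R(q)+o(1)\big)+\e\big(u(q,\theta')-u(q,\theta)+o(|\theta'-\theta|)\big),
\]
where $|\theta'-\theta|$ is the distance in $S^1$. The map $u(q,\cdot)$ embeds $S^1$ into the plane $\xi_q$, which is transverse to $R(q)$. For large $k$, the norm of the right-hand side is thus at least a positive constant times $|t'-t|+\e|\theta'-\theta|$. Hence $t=t'$, a contradiction.
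\end{proof}

\subsection{The Proof of Theorem \ref{thmA}}\label{ss:end}
We first check that at most two prime closed orbits in $\Sigma$ have the same image in $M$. The velocity of a geodesic determines the $Y$-component of its lift through the Legendre transform. By \eqref{e:lambda}, the difference $\varrho$ of the $\rho$-components of two lifts of an arc $q(t)$ satisfies $\dot\varrho\,\alpha+\varrho\,\iota_{\dot q}d\alpha=0$. Restricting to $\xi$ gives $\varrho=0$. So an oriented arc determines the orbit. Three closed geodesics with the same image share an arc, by Baire's theorem, and two of them traverse it in the same direction. This proves the claim.

Assume that $\xi$ is coorientable, and fix $C>\max_KT$. By Theorem \ref{t:bif}, the geodesic given by $\gamma_{j,k}$ has length at most $2\sqrt{jkC}$ for large $k$. Lemmas \ref{l:prime} and \ref{l:simple} give
\[
\liminf_{\ell\to\infty}\frac{\cG_{\rm s}(\ell)}{\ell^2}\geq\frac1{8C},\qquad
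\liminf_{\ell\to\infty}\frac{\cG(\ell)}{\ell^2}\geq\frac1{8C}\sum_{j\in\mathcal J}\frac1j\Big(1-\frac1j\Big)
\]
for every finite set $\mathcal J$ of admissible primes. The sum of the reciprocals of the primes diverges, so the theorem follows in this case.

If $\xi$ is not coorientable, we apply the above on the coorientation double cover. Closed geodesics project to closed geodesics of the same length, and at most two prime orbits project onto the same orbit. It remains to check that the geodesics of Lemma \ref{l:simple} stay simple. The deck involution sends $\alpha$ to $-\alpha$ and so reverses the Reeb flow. If it preserved a closed Reeb orbit, it would have a fixed point on that orbit. Hence every closed Reeb orbit is disjoint from its image under the involution. By compactness, the same is true of $\Pi\circ\gamma_{1,k}$ for large $k$, and its projection is simple.\hfill\qed

\section{Theorem \ref{thmB}, Preliminaries}\label{s:prelim}

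\subsection{A Robust Bound on the Period}
The set of periods of closed Reeb orbits of $\alpha$ is closed and has measure zero \cite[Section 2]{Iri}. We also need the following consequence of the theory of spectral invariants in embedded contact homology.

\begin{theorem}[\cite{Hut,CHR,Iri}]\label{t:ech}
Let $\alpha$ be a contact form on a closed connected three-manifold. There is $c>0$ such that, for every smooth $f>0$, the form $f\alpha$ has a closed Reeb orbit of period at most $c\max f$.
\end{theorem}

Indeed, the spectral invariant $c_\sigma(f\alpha)$ of a non-zero class $\sigma$ is a finite sum of periods of $f\alpha$, and it lies between $c_\sigma(\alpha)\min f$ and $c_\sigma(\alpha)\max f$. The volume theorem of \cite{CHR} provides a class with $c:=c_\sigma(\alpha)>0$. These facts are collected, for possibly degenerate forms, in \cite[Section 2]{Iri}.

From now on we fix a number $C>2c$ which is not a period of $\alpha$.

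\begin{lemma}\label{l:robust}
Every smooth one-form $\alpha'$ sufficiently $C^1$-close to $\alpha$ is a contact form with a closed Reeb orbit of period at most $C$.
\end{lemma}

\begin{proof}
The forms $\alpha+s(\alpha'-\alpha)$, $s\in[0,1]$, are contact, and their Reeb fields $R_s$ are uniformly bounded. Gray's isotopy $\psi_s$ pulls them back to $f_s\alpha$, where $\partial_s\log f_s=(\alpha'-\alpha)(R_s)\circ\psi_s$. Hence $f_1\leq2$ if $\alpha'$ is close to $\alpha$, and Theorem \ref{t:ech} applies.
\end{proof}

\subsection{The Transverse Surface}
For the rest of the paper we assume that all closed orbits of $\alpha$ are degenerate and that $\alpha$ is not Zoll. Let $K$ be the union of the closed orbits of period at most $C$. It is compact and non-empty. We will show that it is an essential family.

\begin{lemma}\label{l:section}
The function $T$ is continuous on $K$, and $\xi|_K$ is trivial. There is a smooth map $f$ from a neighborhood of $K$ to $S^1$ with $df(R)>0$ and with degree one on each orbit in $K$.
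\end{lemma}

\begin{proof}
Suppose that $q_n\to q$ in $K$ and that $T(q_n)$ converges. The limit is $jT(q)$ for some $j\geq1$. Since $L_q$ is unipotent, $1+L_q+\dots+L_q^{j-1}$ is invertible. By \eqref{e:SS}, the $j$-periodic points near $q$ of a local return map are fixed points. So $j=1$, and $T$ is continuous.

If $K=M$, then $T$ is a continuous function on a connected space with values in a null set. It is therefore constant (compare \cite[Section 3]{BBS}), and $\alpha$ is Zoll. Thus $K\neq M$, and Alexander duality gives $\check H^3(K;\Z)=H_0(M,M\setminus K;\Z)=0$.

The formula $s\cdot q:=\phi^{sT(q)}(q)$ defines a free continuous $S^1$-action on $K$. Small transverse discs give local sections. So $K\to K/S^1$ is a principal bundle, and its base is locally homeomorphic to subsets of the plane. In the Gysin sequence
\[
\check H^3(K;\Z)\longrightarrow\check H^2(K/S^1;\Z)\longrightarrow\check H^4(K/S^1;\Z)
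\]
the outer groups vanish, and hence so does the middle one. Therefore all principal circle bundles and all oriented plane bundles over $K/S^1$ are trivial. In particular, $K\cong (K/S^1)\times S^1$.

The bundle $\xi|_K$ is the mapping torus of $L$ acting on a trivial bundle over $K/S^1$. Since $L$ is joined to the identity by the automorphisms $1+s(L-1)$, the bundle $\xi|_K$ is trivial.

Finally, approximate the projection $K\to S^1$ within $1/4$ by a smooth map $f_1$ defined near $K$. The integral of $df_1$ over an orbit arc in $K$ of duration $C$ is at least $1-\frac12$. The form $\frac1C\int_0^C(\phi^t)^*df_1\,dt$ is therefore positive on $R$ near $K$. It is cohomologous to $df_1$, so it is the differential of the required map $f$.
\end{proof}

Put $B:=f^{-1}(0)$, $K_0:=K\cap B$, $\beta:=\alpha|_B$ and $\omega:=d\beta$. The first return map $P$ is defined near $K_0$, and $P^*\beta-\beta$ is the differential of the return time. As $T<C$ on $K$, the fixed points of $P$ near $K_0$ are exactly the points of $K_0$. We shrink $B$ around $K_0$ whenever necessary.

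\subsection{The Generating Function}
Identify $TB$ with $T^*B$ by $v\mapsto\iota_v\omega$, and let $\lambda_B$ be the Liouville form. We apply the Lagrangian neighborhood theorem \cite{Wei} to the diagonal of $B\times B$, with the antidiagonal as Lagrangian complement. It gives an embedding $(e_-,e_+)$ of a fiberwise convex neighborhood of the zero section of $TB$ into $B\times B$ such that
\[
e_+^*\omega-e_-^*\omega=d\lambda_B,\qquad e_\pm(z,v)=z\pm\tfrac12v+O(|v|^2).
\]

\begin{lemma}\label{l:gen}
There is a smooth function $S$ with critical set $K_0$ which satisfies \eqref{e:generates}, and $DX_S=L-1$ on $K_0$. For $s\in[0,1]$, the map $z\mapsto e_+(z,sX_S(z))$ has an inverse $\zeta_s$ near $K_0$. The Hamiltonian
\[
H_s:=S\circ\zeta_s
\]
generates an isotopy $P_s$ near $K_0$ with $P_0=\mathrm{id}$ and $P_1=P$.
\end{lemma}

\begin{proof}
On $K_0$ put $N:=L-1$. Since $-1$ is not an eigenvalue of $L$, near $K_0$ the graph of $P$ is the image under $(e_-,e_+)$ of a vector field $V$. Its zero set is $K_0$, where $DV=2(L-1)(L+1)^{-1}=N$. The form $e_+^*\beta-e_-^*\beta-\lambda_B$ is closed and restricts to zero on the zero section, so it is exact. Since $P^*\beta-\beta$ is exact, so is $V^*\lambda_B=\iota_V\omega$. Thus $V=X_S$ for a function $S$.

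If $x=e_-(z,V(z))$ tends to a point of $K_0$, then
\[
P(x)-x=(1+o(1))V(z),\qquad V(x)=\big(1-\tfrac12N+o(1)\big)V(z).
\]
This implies \eqref{e:generates}, because $(1-\frac12N)^{-1}=\frac12(1+L)$.

The maps $z\mapsto e_\pm(z,sV(z))$ fix $K_0$ and have the invertible differentials $1\pm\frac s2N$ there. So they embed a neighborhood of $K_0$. Define $P_s$ by $P_s(e_-(z,sV(z)))=e_+(z,sV(z))$. The graphs of the maps $P_s$ form a path of Lagrangian submanifolds. Contracting the symplectic form with the velocity of this path gives a one-form on each of them, which does not depend on the parametrization. In the parametrization by $z$ it is $dS$. In the parametrization by $(x,P_s(x))$ it is $P_s^*(\iota_{V_s}\omega)$, where $V_s$ is the vector field generating $P_s$. Hence $\iota_{V_s}\omega=d(S\circ\zeta_s)$.
\end{proof}

\begin{lemma}\label{l:metric}
For every $\eta>0$ there is a Riemannian metric on $B$ with area form $\omega$ such that $\|L-1\|\leq\eta$ on $K_0$.
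\end{lemma}

\begin{proof}
A nilpotent endomorphism has arbitrarily small norm for a suitable inner product. So suitable metrics exist near each point of $K_0$. The inequality $|(L-1)v|^2\leq\eta^2|v|^2$ is linear in the metric, so it survives gluing by a partition of unity. A conformal change adjusts the area form without affecting the operator norm.
\end{proof}

\section{Theorem \ref{thmB}, Step 1: Removing Critical Points}\label{s:crit}
Fix a Riemannian metric on $B$. For small $r>0$, let $\cN_r$ be the open $r$-neighborhood of $K_0$.

\begin{lemma}\label{l:remove}
Suppose that $\cN_r$ contains no essential block, and let $m>0$ be such that $|dS|\leq m$ on $\cN_r$. Then there is a smooth function $\tilde S$ on $B$ without critical points, equal to $S$ outside a compact subset of $\cN_r$, such that
\[
|\tilde S-S|\leq r,\qquad |d\tilde S|\leq2m\qquad\text{on }\cN_r .
\]
\end{lemma}

\begin{proof}
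By Sard's theorem, $\Lambda:=S(K_0)$ is a compact null set. Choose a compact surface with smooth boundary $D\subset\cN_{r/3}$ which contains $K_0$ in its interior. Since $dS\neq0$ along $\partial D$, a small perturbation of $\partial D$ makes $S|_{\partial D}$ a Morse function with no critical value in $\Lambda$. Choose also a cut-off function $\chi_0\colon B\to[0,1]$, supported in $\cN_r$ and equal to $1$ on $\cN_{r/2}$.

Let $\delta>0$ be small; in particular, let $3\delta\leq r$ and
\begin{equation}\label{e:delta}
2\delta\,|d\chi_0|<|dS|\qquad\text{on }\operatorname{supp}d\chi_0 .
\end{equation}
Cover $\Lambda$ by the interiors of finitely many disjoint intervals $[a_i,b_i]$, each meeting $\Lambda$, of total length at most $\delta$.\medskip

\textit{Constructing blocks.} For values near $\Lambda$, the curve $\partial D$ is uniformly transverse to the levels of $S$, and distinct points of $\partial D$ on the same level are uniformly separated. So for small $\delta$, each $D\cap S^{-1}([a_i,b_i])$ is a surface with corners. Its sides are arcs of $\partial D$ of length $O(\delta)$ which run from the level $a_i$ to the level $b_i$ and are uniformly separated from each other.

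Near each side, use as coordinates $S$ and a function constant along gradient lines. The side is then a graph over $[a_i,b_i]$. We slide it along the levels of $S$ to the gradient arc through its lower endpoint. The components of the resulting surfaces are finitely many disjoint blocks in $\cN_{r/2}$, and their interiors cover $K_0$.\medskip

\textit{Removing the critical points.} Let $W$ be one of these blocks. It is not essential, so $\partial_-W$ is non-empty, connected, and has the same Euler characteristic as $W$. If $\partial_-W$ is an arc, then $W$ is a rectangle bounded by $\partial_-W$, $\partial_+W$ and two gradient arcs. If $\partial_-W$ is a circle, then $W$, being orientable, is an annulus bounded by $\partial_-W$ and $\partial_+W$. In both cases, by the uniqueness of collars, there is a diffeomorphism $W\to\partial_-W\times[a_i,b_i]$ whose second component equals $S$ near $\partial W$. Replacing $S$ by this component in every block gives a function $S'$ without critical points, and $|S'-S|\leq\delta$.\medskip

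\textit{Making the gradient small.} We have no bound for $dS'$ on the blocks, but there $S'$ takes values in the intervals $[a_i,b_i]$. Choose a diffeomorphism $\varphi$ of $\R$ with $0<\varphi'\leq1$ and $|\varphi-\mathrm{id}|\leq2\delta$, whose derivative on these intervals is so small that $|d(\varphi\circ S')|\leq m$ on the blocks. This is possible because their total length is at most $\delta$. Then $g:=\varphi^{-1}-\mathrm{id}$ satisfies $g'\geq0$ and $|g|\leq2\delta$. The equation
\[
\tilde S+\chi_0\,g(\tilde S)=S'
\]
therefore defines a smooth function $\tilde S$ with $|\tilde S-S|\leq3\delta$, and
\[
\big(1+\chi_0\,g'(\tilde S)\big)\,d\tilde S=dS'-g(\tilde S)\,d\chi_0 .
\]
Outside the blocks $S'=S$, so \eqref{e:delta} gives $0<|d\tilde S|\leq2|dS|$. On the blocks $\chi_0=1$ and $\tilde S=\varphi\circ S'$, so $0<|d\tilde S|\leq m$. Outside the support of $\chi_0$ we have $\tilde S=S$.
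\end{proof}

\section{Theorem \ref{thmB}, Step 2: Removing Closed Orbits}\label{s:orbits}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemmas \ref{l:section} and \ref{l:gen}, the set $K$ has properties (i) and (ii) of Definition \ref{d:family}. It remains to prove (iii).

Choose $t_*\in(0,\min_KT)$ so that, after shrinking $B$, the Reeb flow embeds $B\times[0,t_*]$ into $M$. In this flow box, $\alpha=dt+\beta$. Put $n_*:=2C/t_*$. Let $\eta>0$ be such that $n_*\eta$ is smaller than an absolute constant, to be determined by the estimates below, and take the metric of Lemma \ref{l:metric}.

Suppose that (iii) fails for this metric. Then $\cN_r$ contains no essential block for all small $r$. We compute in normal coordinates on balls of radius $20r$ centered at points of $K_0$. The constants implicit in $O(\cdot)$ are absolute once $r$ is small enough. On these balls
\begin{equation}\label{e:small}
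DX_S=O(\eta),\qquad X_S=O(\eta r),
\end{equation}
and consequently
\[
|\zeta_s(x)-x|+|\partial_s\zeta_s(x)|=O(|X_S(x)|),\qquad D\zeta_s=1+O(\eta).
\]

\textit{The new Hamiltonian.} Let $\tilde S$ be given by Lemma \ref{l:remove}, with $m=O(\eta r)$. Choose $\chi\colon B\to[0,1]$ which vanishes on $\cN_{3r}$, equals $1$ outside $\cN_{5r}$, and satisfies $|d\chi|\leq1/r$. On $\cN_{10r}$ define
\[
\tilde\zeta_s(x):=\zeta_{s\chi(x)}(x),\qquad \tilde H_s:=\tilde S\circ\tilde\zeta_s .
\]
We still have $D\tilde\zeta_s=1+O(\eta)$ and $|\tilde\zeta_s(x)-x|=O(|X_S(x)|)$. In particular, $\tilde\zeta_s$ maps no point from outside $\cN_r$ into $\cN_r$. It follows that:
\begin{enumerate}
\item $\tilde H_s=\tilde S$ on $\cN_{3r}$, and $\tilde H_s=H_s$ outside $\cN_{5r}$;
\item $d\tilde H_s=O(\eta r)$ and $\tilde H_s-H_s=O(r)$ on $\cN_{10r}$;
\item $X_{\tilde H_s}=X_S+O(\eta|X_S|)$ on $\cN_{10r}\setminus\cN_r$.
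\end{enumerate}
We extend $\tilde H_s$ by $H_s$, and call its flow $\tilde P_s$.\medskip

\textit{The map $\tilde P_1$ has no periodic point of period at most $n_*$ in $\cN_{6r}$.} Such a point gives a closed trajectory of the one-periodic extension of $X_{\tilde H_s}$. By (2), this trajectory has length $O(n_*\eta r)$, which is less than $r$.

If it meets $\cN_r$, it lies in a disc of radius $2r$ centered on $K_0$. By (1), it is then a closed orbit of the autonomous vector field $X_{\tilde S}$. This field has no zero in the disc, which contradicts the Poincar\'e--Hopf theorem.

If it avoids $\cN_r$, let $x_1$ be a point of it where $|X_S|$ attains its maximum $\mu>0$. By (3), the trajectory has length $O(n_*\mu)$. By (3) and \eqref{e:small}, its velocity differs from the constant vector $X_S(x_1)$ by $O(n_*\eta\mu)$, which is less than $\mu/2$. So it moves strictly monotonically in the direction of $X_S(x_1)$ and cannot close up.\medskip

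\textit{The new contact form.} The Hamiltonian $G_s:=(\tilde H_s-H_s)\circ P_s$ is supported in $\cN_{6r}$ and generates $P_s^{-1}\circ\tilde P_s$. By (2) and \eqref{e:small}, the functions $G_s$ tend to zero in $C^1(B)$ as $r\to0$, uniformly in $s$. The derivative $\partial_sG_s$ also tends to zero, because $\partial_s\zeta_s$, $\partial_s\tilde\zeta_s$ and $\partial_sP_s$ are $O(\eta r)$ on $\cN_{10r}$. Fix a smooth $\varrho\colon[0,t_*]\to[0,1]$ which equals $0$ near $0$ and $1$ near $t_*$. Set
\[
\alpha':=\alpha+\varrho'(t)\,G_{\varrho(t)}\,dt
\]
in the flow box, and $\alpha':=\alpha$ elsewhere. Then $\alpha'\to\alpha$ in $C^1$ as $r\to0$. By Lemma \ref{l:robust}, for small $r$ the form $\alpha'$ has a closed Reeb orbit $\gamma$ of period at most $C$.

In the flow box, $\ker d\alpha'$ is spanned by $\partial_t+\varrho'(t)X_{G_{\varrho(t)}}$. Hence the return map of $\alpha'$ near $K_0$ is $P\circ(P^{-1}\circ\tilde P_1)=\tilde P_1$. For small $r$, each passage through the box takes time at least $t_*/2$. If $\gamma$ met $\cN_{6r}\times[0,t_*]$, it would therefore give a periodic point of $\tilde P_1$ in $\cN_{6r}$ of period at most $n_*$, which we have excluded. So $\gamma$ avoids this set, and it is a closed orbit of $\alpha$ of period at most $C$ which misses $K_0$. This contradicts the definition of $K$.

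Thus (iii) holds, and $K$ is an essential family.
\end{proof}

\end{document}
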